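\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}

\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Gaussian Fluctuations in Three-Dimensional Coulomb Gas Dynamics at General $\beta$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $n$ Brownian particles with Coulomb repulsion on the three-dimensional torus. The inverse temperature, measured on the scale of the interparticle distance, is an arbitrary fixed $\beta>0$. For well separated initial configurations approximating a smooth density, we prove that centred linear statistics are of order $n^{1/6}$ and asymptotically Gaussian, and we compute their covariance. The result extends to every mesoscopic scale, where the limit is in general anisotropic and depends on the whole history of the flow. In equilibrium, at every temperature, the time increments converge to those of an Ornstein--Uhlenbeck process associated with the Gaussian free field. No assumption on phase transitions is made.
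\end{abstract}

\section{Introduction}

Let $g$ be the Coulomb potential on $\mathbb{T}^3=\mathbb{R}^3/\mathbb{Z}^3$, so that $-\Delta g=\delta_0-1$ and $\int g=0$. This paper concerns the It\^o equations
\begin{equation}\label{SDE}
d\lambda_t^i=\sqrt{\frac{2}{\beta}}\,n^{-1/3}dB_t^i-\nabla V(\lambda_t^i)\,dt-\frac1n\sum_{j\neq i}\nabla g(\lambda_t^i-\lambda_t^j)\,dt,\quad 1\le i\le n,
\end{equation}
where the $B^i$ are independent Brownian motions in $\mathbb{R}^3$, $V\in C^\infty(\mathbb{T}^3)$ and $\beta>0$. They describe the overdamped one-component plasma, the three-dimensional counterpart of Dyson Brownian motion. The energy $H_n=\sum_{i<j}g(\lambda^i-\lambda^j)+n\sum_iV(\lambda^i)$ tends to $+\infty$ at collisions and has bounded Laplacian elsewhere. By It\^o's formula, particles started at distinct points therefore never meet (compare \cite{BCF}). The process is reversible with respect to
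\begin{equation}\label{gibbs}
\frac{1}{\mathcal{Z}}\exp\left\{-\beta n^{-1/3}H_n\right\}\prod_{i=1}^nd\lambda^i .
\end{equation}
In this scaling, which is that of \cite{AS,Se2}, the interaction of two neighbouring particles is comparable to the temperature. The gas is expected to crystallize when $\beta$ is large.

The empirical measure $\mu_t^n=\frac1n\sum_i\delta_{\lambda_t^i}$ is approximated by the solution of
\begin{equation}\label{MF}
\partial_t\mu_t+\dv(u_t\mu_t)=0,\qquad u_t=-\nabla(g*\mu_t+V).
\end{equation}
We take $\mu_0$ to be a smooth positive probability density. Along characteristics $\dot\mu=\mu(1+\Delta V-\mu)$, so the density stays bounded, and the usual argument for the planar Euler equation gives a smooth solution for all times (see \cite{BLL}). Our subject is the fluctuation of the linear statistics $\sum_if(\lambda_t^i)$.

\begin{example}
Sample the initial configuration from (\ref{gibbs}) with $V=0$, at any temperature. At time $0$, change the temperature and switch on a potential $V$. Then $\mu_0=1$ and the gas starts to flow. Our results apply to this \emph{quench}, conditionally on the sample. They also apply to deterministic configurations such as smoothly deformed lattices.
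\end{example}

For Dyson Brownian motion on the line the fluctuations are well understood. Israelsson \cite{Is} proved a central limit theorem out of equilibrium for general $\beta$. Bender \cite{Be} computed its mean and covariance and found that they retain a memory of the initial density. See also Spohn \cite{Sp} for equilibrium on the circle, Unterberger \cite{Un} for general potentials, and Huang and Landon \cite{HL} for rigidity and mesoscopic scales. On the line, the quadratic term in the evolution equation of a linear statistic is negligible.

In three dimensions that term has size $n^{1/3}$, while the fluctuations should be of order $n^{1/6}$. Moreover, a particle needs a time of order one to move by one interparticle distance relative to its neighbours. Microscopic and macroscopic time scales thus coincide, and there is no local equilibrium over which the quadratic term could be averaged. We prove nevertheless that its time integral is deterministic up to an error $n^{2/15+\eps}$. This gives a central limit theorem for every $\beta$.

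As far as we know, there is no earlier central limit theorem for (\ref{SDE}) in the literature. Mean-field limits for Coulomb flows were obtained with the modulated energy method, by Duerinckx \cite{Du} in the plane and by Serfaty \cite{Se1} in all dimensions. The fluctuation results for singular interactions in \cite{WZZ,DGR} concern noise of order one, where the fluctuations have size $n^{1/2}$. For the static Coulomb gas in the plane, the central limit theorem at every $\beta$ is due to Lebl\'e and Serfaty \cite{LS} and to Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY}. Armstrong and Serfaty \cite{AS} proved static local laws in every dimension. Serfaty's static central limit theorem in higher dimension \cite{Se2} is conditional, in particular on the absence of a phase transition. We do not settle the static problem. Corollary \ref{equilibrium} shows, however, that any fluctuation beyond the predicted Gaussian one must be constant on bounded time intervals.

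The proof has two parts. The first is a dynamical local law, obtained from a weighted version of the modulated energy of \cite{Du,Se1}. Weighted energies were used for short-range gradient dynamics by Fritz \cite{Fr}. In the second part we observe that the random part of the long-range force acts, to leading order, as a smooth deformation of the configuration. Once this deformation is undone, the remaining force can be removed by Girsanov's theorem in a large region. What is left is a dynamics of finite range, in which distant particles are almost independent by a classical iteration (see \cite{La,Fr}). This improves the bound on the long-range force, and the argument can be repeated. The deformation and the truncation have static relatives in the transport method of \cite{Jo,LS} and the short-range approximation of \cite{BBNY}.

\section{Main results}

Fix $\beta$, $V$, $\mu_0$, a time $T$ and a sequence $1\le\kappa_n=n^{o(1)}$. Let $\Phi_{s,t}$ be the flow of $u$ from time $s$ to time $t$, and put $\Phi_t=\Phi_{0,t}$.

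\begin{definition}
An initial configuration is \emph{admissible} if
\[
W_\infty(\mu_0^n,\mu_0)\le\kappa_nn^{-1/3},\qquad \min_{i\ne j}|\lambda_0^i-\lambda_0^j|\ge\kappa_n^{-1}n^{-1/3}.
\]
Here $W_\infty$ is the smallest $\delta$ for which the two measures can be coupled with all displacements at most $\delta$.
\end{definition}

Unless otherwise stated, the initial configuration is deterministic and admissible. An event has \emph{overwhelming probability} if, for every $D$, it fails with probability at most $n^{-D}$ for large $n$. We write $A\prec B$, or $A=O_\prec(B)$, if for every $\eps>0$ the inequality $|A|\le n^\eps B$ holds with overwhelming probability. The notation is also used for deterministic $A$. All estimates are uniform over admissible configurations and over times in $[0,T]$.

\begin{theorem}\label{rigidity}\emph{(Rigidity)} For every $\beta>0$,
\[
\sup_{t\le T}\max_i|\lambda_t^i-\Phi_t(\lambda_0^i)|\prec n^{-1/3},\qquad
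\sup_{t\le T}\max_{i\ne j}\frac{1}{|\lambda_t^i-\lambda_t^j|}\prec n^{1/3}.
\]
\end{theorem}

The proof is in Section \ref{secrig}.

\begin{definition}
Fix constants $C_0,C_1,\ldots$ and let $n^{-1/3}\le\ell\le1$. A \emph{test function on scale $\ell$} is a function $f$ on $\mathbb{T}^3$, supported in a ball of radius $C_0\ell$, with $\|\nabla^kf\|_\infty\le C_k\ell^{-k}$ for all $k\ge0$.
\end{definition}

Every fixed smooth function is a test function on scale $1$. Given $f$ and $t\le T$, put
\[
Y_t^n(f)=\sum_if(\lambda_t^i)-\Ex\sum_if(\lambda_t^i),
\]
and let $(\varphi_s)_{0\le s\le t}$ solve the adjoint of the linearization of (\ref{MF}),
\begin{equation}\label{dual}
\partial_s\varphi_s+u_s\cdot\nabla\varphi_s+g*\dv(\mu_s\nabla\varphi_s)=0,\qquad\varphi_t=f.
\end{equation}
Define
\[
\Gamma_t^n(f)=\sqrt{\frac2\beta}\,n^{-1/3}\sum_i\int_0^t\nabla\varphi_s(\Phi_s(\lambda_0^i))\cdot dB_s^i .
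\]
The integrands are deterministic, so these variables are centred and jointly Gaussian. The main result is the following.

\begin{theorem}\label{main}\emph{(Gaussian approximation and covariance formula)} Let $\beta>0$ and put $r=n^{1/3}\ell$. Uniformly in $\ell\in[n^{-1/3},1]$ and in test functions $f$ on scale $\ell$,
\begin{equation}\label{approx}
Y_t^n(f)=\Gamma_t^n(f)+O_\prec(r^{2/5}).
\end{equation}
If $f'$ is a test function on the same scale and $\varphi'$ corresponds to $(f',t')$, then
\begin{equation}\label{cov}
\mathbf{Cov}\big(\Gamma_t^n(f),\Gamma_{t'}^n(f')\big)=\frac{2n^{1/3}}{\beta}\int_0^{t\wedge t'}\!\!\int\nabla\varphi_s\cdot\nabla\varphi_s'\,d\mu_s\,ds+O_\prec(1).
\end{equation}
The first term on the right is $O(r)$. In particular $Y_t^n(f)\prec r^{1/2}$.
\end{theorem}

The proof is in Section \ref{secmain}.

\begin{remark}
The proof also gives
\[
\Ex\sum_if(\lambda_t^i)=n\langle\mu_t,f\rangle+n\langle\mu_0^n-\mu_0,\varphi_0\rangle+O_\prec(r).
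\]
The last term contains the microscopic stress of the gas. We do not identify it, and we do not expect it to be determined by $\mu_0$, $V$ and $\beta$ alone.
\end{remark}

\begin{corollary}\label{global}\emph{(Global fluctuations)} Let $f_1,\ldots,f_k\in C^\infty(\mathbb{T}^3)$ and $t_1,\ldots,t_k\le T$, and let $\varphi^j$ correspond to $(f_j,t_j)$. The vector $(n^{-1/6}Y_{t_j}^n(f_j))_{j\le k}$ converges in law, with all moments, to a centred Gaussian vector with covariance
\[
\Lambda_{jl}=\frac2\beta\int_0^{t_j\wedge t_l}\!\!\int\nabla\varphi_s^j\cdot\nabla\varphi_s^l\,d\mu_s\,ds.
\]
\end{corollary}

\begin{proof}
Take $\ell=1$ in Theorem \ref{main}. Since $|Y_t^n(f)|\le Cn$ and $\Gamma_t^n(f)$ is Gaussian, the error bound in (\ref{approx}) also holds in every $L^p$, $p<\infty$.
\end{proof}

On smaller scales the covariance is given by an ordinary differential equation.

\begin{corollary}\label{meso}\emph{(Mesoscopic fluctuations)} Let $\ell=n^{-\theta}$ with $0<\theta<1/3$, let $f\in C_c^\infty(\mathbb{R}^3)$, and let $z_t=\Phi_t(z_0)$ be a flow line. Let the matrix $A_t$ solve
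\begin{equation}\label{oldroyd}
\dot A_t=\nabla u_t(z_t)A_t+A_t\nabla u_t(z_t)^{\mathsf T}-2\mu_t(z_t)A_t+\frac2\beta I,\qquad A_0=0.
\end{equation}
Then $(n\ell^3)^{-1/6}\,Y_t^n\big(f((\cdot-z_t)/\ell)\big)$ converges in law to a centred Gaussian variable with variance
\[
\mu_t(z_t)\int_{\mathbb{R}^3}\nabla f\cdot A_t\nabla f .
\]
\end{corollary}

\begin{proof}
Up to an additive constant, $g*\dv(\mu\nabla\varphi)=-\mu\varphi-g*\dv(\varphi\nabla\mu)$. The function
\[
\varphi_s^0(x)=\exp\Big\{-\int_s^t\mu_\tau(\Phi_{s,\tau}x)\,d\tau\Big\}f\big((\Phi_{s,t}x-z_t)/\ell\big)
\]
solves $\partial_s\varphi^0+u\cdot\nabla\varphi^0-\mu\varphi^0=0$. It therefore solves (\ref{dual}) with a source whose gradient has $L^2$ norm at most $C\|\varphi_s^0\|_2=O(\ell^{3/2})$. By Gronwall's inequality, $\|\nabla(\varphi_s-\varphi_s^0)\|_2=O(\ell^{3/2})$. Put $J_s=D\Phi_{s,t}(z_s)$. Since $\Phi_{s,t}$ carries $\mu_s$ to $\mu_t$,
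\[
\frac1\ell\int|\nabla\varphi_s|^2d\mu_s\longrightarrow\mu_t(z_t)\,e^{-2\int_s^t\mu_\tau(z_\tau)d\tau}\int_{\mathbb{R}^3}|J_s^{\mathsf T}\nabla f|^2
\]
uniformly in $s$. The solution of (\ref{oldroyd}) is $A_t=\frac2\beta\int_0^te^{-2\int_s^t\mu_\tau(z_\tau)d\tau}J_sJ_s^{\mathsf T}ds$. Now apply Theorem \ref{main}.
\end{proof}

\begin{remark}
For small $t$ we have $\frac\beta2A_t=tI+t^2(\nabla u_0-\mu_0I)(z_0)+O(t^3)$. Thus the fluctuations are anisotropic on all mesoscopic scales as soon as $\nabla u_0(z_0)$ is not a multiple of the identity. On the line, in contrast, the bulk mesoscopic fluctuations at a fixed positive time are universal \cite{HL}.
\end{remark}

The next statement, proved in Section \ref{secgibbs}, covers the example in the introduction.

\begin{proposition}\label{gibbsadm}\emph{(Gibbs samples)} Let $V=0$ and $\beta>0$. With overwhelming probability, a sample from (\ref{gibbs}) is admissible for $\mu_0=1$ and $\kappa_n=(\log n)^3$.
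\end{proposition}

\begin{corollary}\label{equilibrium}\emph{(Equilibrium fluctuations)} Let $V=0$ and $\beta>0$, and start (\ref{SDE}) from the law (\ref{gibbs}). Let $\mathcal{X}$ be the centred Gaussian process with
\[
\Ex\,\mathcal{X}_s(f)\mathcal{X}_t(f')=\frac{e^{-|t-s|}}{\beta}\int\nabla f\cdot\nabla f',\qquad f,f'\in C^\infty(\mathbb{T}^3).
\]
Then the finite dimensional distributions of $n^{-1/6}\sum_i\big(f(\lambda_t^i)-f(\lambda_0^i)\big)$, indexed by $(t,f)$, converge to those of $\mathcal{X}_t(f)-\mathcal{X}_0(f)$.
\end{corollary}

\begin{proof}
Let $S=n^{-1/6}\sum_if(\lambda^i)$ and let $P_t$ be the semigroup of (\ref{SDE}). By stationarity we may shift time by any $\tau>0$. With $Y^n$ centred conditionally on $\lambda_0$,
\[
S(\lambda_{\tau+t})-S(\lambda_\tau)=n^{-1/6}\big(Y_{\tau+t}^n(f)-Y_\tau^n(f)\big)+(P_{\tau+t}S-P_\tau S)(\lambda_0).
\]
The Dirichlet form of $S$ equals $\beta^{-1}\int|\nabla f|^2$, and $e^{-2a\tau}(1-e^{-at})^2\le at^2/\tau$ for $a\ge0$. By the spectral theorem, the last term has second moment at most $Ct^2/\tau$, uniformly in $n$.

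For the first term use Proposition \ref{gibbsadm} and Corollary \ref{global}. Here $\mu=1$, $u=0$ and $\nabla\varphi_s=e^{s-t}\nabla f$. The limiting covariance at times $\tau+s$ and $\tau+t$ is therefore $\beta^{-1}(e^{-|t-s|}-e^{-2\tau-s-t})\int\nabla f\cdot\nabla f'$. Let $n\to\infty$ and then $\tau\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{rigidity}}\label{secrig}

From now on we use microscopic coordinates. Put $L=n^{1/3}$, $\sigma=\sqrt{2/\beta}$ and $x_i(t)=L\lambda_t^i$. On the torus of side $L$ define
\[
G(x)=L^{-1}g(x/L),\quad K=-\nabla G,\quad\rho_t(x)=\mu_t(x/L),\quad U_t(x)=Lu_t(x/L).
\]
We write $|x|$ for the distance to $0$ and set $K(0)=0$. For each $k\ge0$,
\[
|\nabla^kG|\le C|x|^{-1-k},\qquad|\nabla^k\rho|\le CL^{-k},\qquad|\nabla^kU|\le CL^{1-k}.
\]
With $\nu_t=\sum_i\delta_{x_i(t)}-\rho_t$, equation (\ref{SDE}) becomes
\begin{equation}\label{micro}
dx_i=\big(U_t(x_i)+F_i\big)dt+\sigma\,dB^i,\qquad F_i=K*\nu_t(x_i).
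\end{equation}

Let $\bar x_i(t)$ be the flow line of $U$ starting at $x_i(0)$. The flow is bi-Lipschitz uniformly in $n$. Transporting the initial coupling gives a decomposition
\begin{equation}\label{cells}
\rho_t=\sum_im_i(t),\qquad m_i(t)\text{ a probability measure on }B(\bar x_i(t),C\kappa_n).
\end{equation}
In particular, a ball of radius $s\ge\kappa_n$ contains at most $Cs^3$ of the points $\bar x_i(t)$.

Fix a smooth radial probability density $\eta$ supported in $B(0,1/2)$, and put
\[
G_0=\frac{1}{4\pi|\cdot|}-\frac{1}{4\pi|\cdot|}*\eta*\eta,\qquad K_0=-\nabla G_0 .
\]
By Newton's theorem, $G_0\ge0$ is supported in $B(0,1)$, and $K_0(x)=k_0(|x|)x/|x|^3$ with $k_0\ge0$ continuous and $k_0(0)=1/4\pi$. Comparing Laplacians and means gives
\begin{equation}\label{split}
G=G*\eta*\eta+G_0-L^{-3}\textstyle\int G_0 .
\end{equation}
The smeared electric field $E=K*\eta*\nu$ is a gradient, and $\dv E=\eta*\nu$. By (\ref{split}),
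\begin{equation}\label{force}
F_i=\eta*E(x_i)+S_i+O(1),\qquad S_i=\sum_{j\ne i}K_0(x_i-x_j).
\end{equation}
Let $N(x)$ be the number of particles in $B(x,5)$, and let
\[
p_i=\sum_{j:\,0<|x_j-x_i|\le1}\frac{1}{|x_i-x_j|}.
\]
Testing $\dv E=\eta*\nu$ against a cutoff function gives $N(x)\le C+C\int_{B(x,7)}|E|$.

\subsection*{The local energy}

Fix a small $\eps>0$, put $R=n^\eps$, and choose $\delta>0$ with $L^\delta=R^{0.01}$. Constants in this section may depend on $\eps$. Given a flow line $\gamma$ of $U$, let $\chi(t,x)=\chi_0(x-\gamma(t))$, where
\[
\chi_0(x)=\Big(1+\frac{L^2}{R^2}\sum_{k=1}^3\sin^2\frac{\pi x^{(k)}}{L}\Big)^{-(3-\delta)/2}\asymp\Big(1+\frac{|x|}{R}\Big)^{-3+\delta}.
\]
Then $\chi\le1$, $\int\chi\le CR^{3.01}$ and $|\nabla\chi_0|\le C\chi_0/(R+|x|)$. Since $U$ is Lipschitz,
\begin{equation}\label{weight}
R|\nabla\chi|+R^2|\nabla^2\chi|+|\partial_t\chi+U\cdot\nabla\chi|\le C\chi .
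\end{equation}
Because $3-\delta<3$, the weights $\chi$ and $1/\chi$ are in the Muckenhoupt class $A_2$, uniformly in $R$ and $L$. Calder\'on--Zygmund operators are bounded on $L^2(\omega)$ for $\omega\in A_2$, with a norm controlled by the $A_2$ constant \cite{CF}. We use this for second order Riesz transforms, in particular for the projection $\Pi=\nabla\Delta^{-1}\dv$ onto gradients.

Write $\chi_i=\chi(t,x_i)$ and define
\[
\cE=\int\chi\Big(1+\frac12|E|^2\Big)+\frac12\sum_{i\ne j}\chi_iG_0(x_i-x_j),\qquad\cD=\sum_i\chi_i|F_i|^2 .
\]
The bound on $N$ and the inequality $1/|x|\le C(1+G_0(x))$ give
\begin{equation}\label{basic}
\int\chi N^2+\sum_i\chi_i(1+p_i)\le C\cE .
\end{equation}

Let $\gamma(0)$ range over a $1$-net of the torus with $O(n)$ points. Let $\tau$ be the first time at which one of the corresponding energies reaches
\[
\bar e=R^{3.1}.
\]
At time $0$, admissibility gives $p_i\le n^{o(1)}$. Also $|E|\le n^{o(1)}$, by (\ref{cells}) and the bound $|\nabla K*\eta|\le C(1+|x|)^{-3}$. Hence $\cE(0)\le R^{3.02}$ for large $n$.

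Every point stays within a bounded distance of one of the flow lines. Thus, up to time $\tau$ and for all $x$,
\begin{equation}\label{crude}
\int_{B(x,R)}|E|^2+N(x)^2+|E(x)|^2+\sum_{|x_j-x|\le5}p_j\le C\bar e .
\end{equation}
The pointwise bound on $E$ is the interior gradient estimate for the Poisson equation, since $|\dv E|\le C(1+N)$.

The flux of energy involves the singular quantities $p_i$. The first lemma bounds them by the forces.

\begin{lemma}\label{virial}
Up to time $\tau$, we have $p_i\le C(\bar e+\hat F_i)^{4/7}$, where $\hat F_i=\sum_{|x_j-x_i|\le3}|F_j|$.
\end{lemma}

\begin{proof}
Translate so that $x_i=0$. Let $\psi$ be a vector field supported in $B(0,3)$, smooth away from $0$, and equal to $x|x|^{-3/4}$ in $B(0,2)$. Then
\[
\sum_j\psi(x_j)\cdot S_j=\sum_{j<k}\big(\psi(x_j)-\psi(x_k)\big)\cdot K_0(x_j-x_k).
\]
By (\ref{force}) and (\ref{crude}), the left side is at most $C(\bar e+\hat F_i)$.

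Only pairs at distance at most $1$ contribute on the right. If such a pair is not contained in $B(0,2)$, the segment joining it avoids $B(0,1)$, and its contribution is at least $-C/|x_j-x_k|$. By (\ref{crude}), these terms sum to at least $-C\bar e$. In $B(0,2)$ we have $\nabla\psi\ge\frac14|x|^{-3/4}I$. So all other terms are nonnegative, and a pair within distance $s$ of the origin contributes at least $cs^{-7/4}$ when $s$ is below a fixed constant $s_*$.

Let $s_k$ be the distance from $x_i$ to its $k$-th nearest neighbour. We have shown that $k^2s_k^{-7/4}\le C(\bar e+\hat F_i)$ if $s_k\le s_*$. The same holds if $s_*<s_k\le1$, because then $k^2\le N(x_i)^2\le C\bar e$. Hence $1/s_k\le C(\bar e+\hat F_i)^{4/7}k^{-8/7}$ whenever $s_k\le 1$, and we sum over $k$.
\end{proof}

\begin{lemma}\label{gradient}
Write $\nabla_{x_i}\cE=-\chi_iF_i+e_i$. Up to time $\tau$,
\[
\sum_i|e_i|^2/\chi_i\le C\cE+CR^{-1}\cD .
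\]
\end{lemma}

\begin{proof}
The derivative of $E$ with respect to $x_i$ in a direction $a$ is $-\Pi(\eta(\cdot-x_i)a)$. So the gradient of $\frac12\int\chi|E|^2$ is $-\eta*\Pi(\chi E)(x_i)$. The gradient of the pair term is
\[
\frac12\nabla\chi(x_i)\sum_{j\ne i}G_0(x_i-x_j)-\sum_{j\ne i}\frac{\chi_i+\chi_j}{2}K_0(x_i-x_j)=-\chi_iS_i+O(\chi_ip_i/R).
\]
Put $H=\Pi(\chi E)-\chi E$. By (\ref{force}) and (\ref{weight}),
\begin{equation}\label{four}
|e_i|\le C\chi_i+\frac CR\chi_i\,\eta*|E|(x_i)+\frac CR\chi_ip_i+\eta*|H|(x_i).
\end{equation}
We bound the contribution of each term to $\sum|e_i|^2/\chi_i$. The first gives $C\cE$ by (\ref{basic}). The second gives at most $CR^{-2}\int\chi N|E|^2\le CR^{-2}\bar e^{1/2}\cE\le C\cE$.

For the third term use Lemma \ref{virial}. If $\hat F_i\le\bar e$, then $p_i\le C\bar e^{4/7}\le R^2$, and these indices contribute $C\cE$ by (\ref{basic}). If $\hat F_i>\bar e$, then by Cauchy--Schwarz and (\ref{crude}),
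\[
p_i^2\le C\bar e^{-6/7}\hat F_i^2\le C\bar e^{-6/7+1/2}\sum_{|x_j-x_i|\le3}|F_j|^2 .
\]
Each $j$ occurs for at most $C\bar e^{1/2}$ indices $i$. So these indices contribute at most $CR^{-2}\bar e^{1/7}\cD\le CR^{-1}\cD$.

For the last term, note that $\dv H=0$ and $\curl H=-\nabla\chi\times E$. The weighted estimates in $L^2(1/\chi)$ show that $\tilde H=\chi^{-1/2}H$ satisfies
\[
\|\tilde H\|_2^2+R^2\|\nabla\tilde H\|_2^2\le C\cE .
\]
By Jensen's inequality, the contribution is at most a constant times
\[
\sum_i\eta*|\tilde H|^2(x_i)=\int|\tilde H|^2(\eta*\rho+\dv E)\le C\cE+2\int|E||\tilde H||\nabla\tilde H| .
\]
Divide the torus into cubes of side comparable to $R$. On each cube, $\|E\|_3\le C\bar e^{1/2}$ by (\ref{crude}), and $\|\tilde H\|_6\le C(\|\nabla\tilde H\|_2+\|\tilde H\|_2/R)$ by Sobolev's inequality. By H\"older's inequality and summation over the cubes, the last integral is at most $C\bar e^{1/2}R^{-2}\cE\le C\cE$.
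\end{proof}

\begin{lemma}\label{transport}
We have $\big(\partial_t+\sum_iU(x_i)\cdot\nabla_{x_i}\big)\cE\le C\cE$ and $\sum_i\Delta_{x_i}\cE\le C\cE$.
\end{lemma}

\begin{proof}
The first operator sends $\nu$ to $-\dv(U\nu)$, and hence $E$ to $\dot E=-\Pi(\eta*(U\nu))$. Since $U$ is Lipschitz and $E$ is a gradient,
\begin{align*}
\eta*(U\nu)&=U\dv E+O(1+N)\\
&=\nabla(U\cdot E)+\curl(U\times E)+O(1+N+|E|).
\end{align*}
The projection $\Pi$ fixes gradients and annihilates curls, and $\nabla(U\cdot E)=(U\cdot\nabla)E+O(|E|)$. By (\ref{basic}) and the weighted estimate, $\dot E+(U\cdot\nabla)E$ has norm at most $C\cE^{1/2}$ in $L^2(\chi)$. An integration by parts and (\ref{weight}) now bound the derivative of $\int\chi|E|^2$ by $C\cE$. The integral $\int\chi$ is constant. For the pair term use (\ref{weight}), (\ref{basic}) and $|(U(x)-U(y))\cdot K_0(x-y)|\le C/|x-y|$.

For the second claim, $\Delta_{x_i}E=\nabla\eta(\cdot-x_i)$, and $\int\chi|\nabla_{x_i}E|^2\le C\chi_i$ by the weighted estimate. So the field term contributes at most $C\sum_i\chi_i+C\int\chi N|E|\le C\cE$. In the pair term, $\Delta G_0$ is bounded away from the origin. The cross terms for $(i,j)$ and $(j,i)$ combine to $(\nabla\chi(x_i)-\nabla\chi(x_j))\cdot\nabla G_0(x_i-x_j)=O(\chi_i/|x_i-x_j|)$. Thus the pair term contributes at most $C\sum_i\chi_ip_i\le C\cE$.
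\end{proof}

We can now prove Theorem \ref{rigidity}. By Lemma \ref{gradient}, up to time $\tau$ and for large $n$,
\[
\sum_iF_i\cdot\nabla_{x_i}\cE\le-\tfrac12\cD+C\cE,\qquad\sum_i|\nabla_{x_i}\cE|^2\le C(\cD+\cE).
\]
Let $\cM$ be the martingale part of $\cE$, stopped at $\tau$. It\^o's formula and Lemma \ref{transport} give, for some $c>0$,
\[
d\cE\le C\cE\,dt+d\cM-c\,d\langle\cM\rangle .
\]
By the exponential martingale inequality, $\sup(\cM-c\langle\cM\rangle)\le R$ except with probability $e^{-2cR}$. Take a union bound over the flow lines. With overwhelming probability, Gronwall's inequality bounds all the energies by $CR^{3.02}<\bar e$ on $[0,\tau\wedge T]$, and so $\tau>T$.

Since $\eps$ was arbitrary, (\ref{crude}) and (\ref{force}) give
\begin{equation}\label{locallaw}
\sup_{t\le T}\Big(\|E\|_\infty+\|N\|_\infty+\max_ip_i+\max_i|F_i|\Big)\prec1 .
\end{equation}
The bound on $p_i$ is the second assertion of the theorem. The bound on $F_i$, equation (\ref{micro}) and Gronwall's inequality give $\sup_t\max_i|x_i-\bar x_i|\prec1$, which is the first. \qed

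\section{Proof of Theorem \ref{main}}\label{secmain}

We regard $f$ and $\varphi_s$ as functions of the microscopic variable, so that $f$ has scale $r\in[1,L]$. Put
\[
v_s=\nabla\varphi_s,\qquad\bar\nu_t=\Ex\nu_t,\qquad\tilde\nu_t=\nu_t-\bar\nu_t .
\]
Then $Y_t^n(f)=\langle\tilde\nu_t,f\rangle$ and $\Gamma_t^n(f)=\sigma\sum_i\int_0^tv_s(\bar x_i)\cdot dB^i$.

Write $h^*(x)=\sup_{B(x,1)}|h|$. For a function of two variables, the supremum is taken in each of them. By (\ref{cells}) and Theorem \ref{rigidity},
\begin{equation}\label{first}
|\langle\nu_t,h\rangle|+|\langle\bar\nu_t,h\rangle|\prec\|(\nabla h)^*\|_1
\end{equation}
simultaneously for all $t\le T$ and all smooth $h$. The bound for $\bar\nu_t$ follows by taking expectations, since $|\langle\nu_t,h\rangle|\le Cn\|(\nabla h)^*\|_1$ always holds.

\begin{lemma}\label{dualest}
Fix $C'$, $k\ge1$ and $q\in\{1,2\}$. Uniformly in $s\le t$ and $1\le R\le r$,
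\[
\Big\|\sup_{|z|\le C'R}|\nabla^k\varphi_s(\cdot+z)|\Big\|_q\prec r^{3/q-k}.
\]
Moreover, $\|v_s\|_2^2\le Cr$.
\end{lemma}

\begin{proof}
Differentiating (\ref{dual}) gives $\partial_sv+(U\cdot\nabla)v+(\nabla U)v-\Pi(\rho v)=0$. On the unit torus this is a transport equation with smooth coefficients, perturbed by an operator that is bounded on every $W^{j,p}$, $1<p<\infty$. So it propagates these norms. Rescaling gives $\|\nabla^k\varphi_s\|_p\le C_{k,p}r^{3/p-k}$ for $k\ge1$. Taking $p$ close to $1$ and using H\"older's inequality gives the $L^1$ bound up to a factor $n^\eps$. Finally, by Sobolev's inequality on balls of radius comparable to $R$, the norm in the statement is at most $C\sum_{j\le4}R^j\|\nabla^{k+j}\varphi_s\|_q$.
\end{proof}

Fix a smooth radial cutoff $\zeta$, equal to $1$ on $B(0,1/2)$ and supported in $B(0,1)$. For $1\le R\le\min(r,L/10)$ put
\[
K^<=\zeta(\cdot/R)K,\qquad K^>=K-K^< .
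\]
Let $k_s(x,y)=(v_s(x)-v_s(y))\cdot K(x-y)$, and define $k_s^<$ and $k_s^>$ in the same way. These kernels are symmetric and vanish on the diagonal. For $j=0,1$, with $a=R+|x-y|$,
\[
|\nabla_x^{1+j}\nabla_yk^>|\le C\Big(\frac{j\,|\nabla^2v(x)|}{a^3}+\frac{|\nabla v(x)|+|\nabla v(y)|}{a^{3+j}}+\frac{|v(x)-v(y)|}{a^{4+j}}\Big).
\]
Write $v(x)-v(y)$ as an integral of $\nabla v$ along a segment and apply Lemma \ref{dualest}. This gives
\begin{equation}\label{kernel}
\iint(\nabla_x\nabla_yk_s^>)^*\prec r,\qquad\iint(\nabla_x^2\nabla_yk_s^>)^*\prec\frac rR .
\end{equation}

\begin{lemma}\label{decomposition}
Formula (\ref{cov}) holds. Moreover,
\begin{equation}\label{duhamel}
\langle\nu_t,f\rangle=\langle\nu_0,\varphi_0\rangle+\Gamma_t^n(f)+\int_0^tQ_s\,ds+O_\prec(1),
\end{equation}
where
\[
Q_s=\frac12\iint k_s\,d\nu_s\,d\nu_s+\frac1\beta\sum_i\Delta\varphi_s(x_i),\qquad\sup_{s\le t}|Q_s|\prec r .
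\]
\end{lemma}

\begin{proof}
Since $K$ is odd,
\[
\sum_iv(x_i)\cdot F_i=\frac12\iint k\,d\nu\,d\nu+\langle\nu,G*\dv(\rho v)\rangle .
\]
By It\^o's formula and (\ref{dual}), $d\langle\nu_s,\varphi_s\rangle=Q_s\,ds+\sigma\sum_iv_s(x_i)\cdot dB^i$. Replacing $x_i$ by $\bar x_i$ in the last term changes it by a martingale with quadratic variation $O_\prec(\sup_s\|(\nabla v_s)^*\|_2^2)=O_\prec(1/r)$. This proves (\ref{duhamel}).

By (\ref{cells}), $\sum_i(v\cdot v')(\bar x_i)$ differs from $\int v\cdot v'\rho$ by $O_\prec(\|(\nabla(v\cdot v'))^*\|_1)$. This is $O_\prec(1)$ by Cauchy--Schwarz and Lemma \ref{dualest}, which proves (\ref{cov}).

To bound $Q_s$ take $R=1$. By (\ref{locallaw}), the term with $k^<$ and the term with $\Delta\varphi$ are $O_\prec(\|(\nabla v)^*\|_1)=O_\prec(r)$. For the term with $k^>$, apply (\ref{first}) in each variable and use (\ref{kernel}).
\end{proof}

For $\alpha\in[1/2,1]$, let $\mathrm{H}(\alpha)$ be the statement that
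\[
\langle\tilde\nu_t,f\rangle\prec r^\alpha
\]
uniformly in $t\le T$, in $r\in[1,L]$ and in test functions $f$ of scale $r$, for every choice of the constants $C_k$.

We always have $|\langle\nu_t,f\rangle|\le Cn$, and $\Gamma_t^n(f)$ is centred Gaussian with variance $O_\prec(r)$. Taking expectations therefore shows that, for deterministic $c$ and $\gamma\ge0$,
\begin{equation}\label{centre}
\int_0^tQ_s\,ds=c+O_\prec(r^\gamma)\quad\Longrightarrow\quad\langle\tilde\nu_t,f\rangle=\Gamma_t^n(f)+O_\prec(r^\gamma).
\end{equation}
In particular, Lemma \ref{decomposition} proves $\mathrm{H}(1)$.

\begin{lemma}\label{far}
Let $w_t=K^>*\tilde\nu_t$. If $\mathrm{H}(\alpha)$ holds, then for each $k\ge0$,
\begin{equation}\label{wbound}
\sup_{t\le T}\|\nabla^kw_t\|_\infty\prec R^{\alpha-2-k}.
\end{equation}
Moreover,
\begin{equation}\label{Qfar}
\sup_{s\le t}\Big|\iint k_s^>\,d\nu_s\,d\nu_s-\iint k_s^>\,d\bar\nu_s\,d\bar\nu_s\Big|\prec\frac rR .
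\end{equation}
\end{lemma}

\begin{proof}
A dyadic partition of unity writes each component of $\nabla^kK^>(x-\cdot)$ as $\sum_aa^{-2-k}f_a$. Here $a$ runs over dyadic scales between $R$ and $L$, and $f_a$ is a test function of scale $a$. This gives (\ref{wbound}) at fixed $(t,x)$. By (\ref{micro}) and (\ref{locallaw}), with overwhelming probability all paths are $\frac13$-H\"older with constant at most $n$. A union bound over a grid of polynomial size then gives the supremum.

The same argument, applied to $G*\eta$ and using $\mathrm{H}(1)$, gives $\sup_t\|G*\eta*\tilde\nu_t\|_\infty\prec1$. For smooth $h$ we have
\[
\langle\tilde\nu_t,\eta*h\rangle=-\int(G*\eta*\tilde\nu_t)\,\Delta h,\qquad|h-\eta*h|\le C(\nabla^2h)^* .
\]
The total variation of $\tilde\nu_t$ on unit balls is $O_\prec(1)$. Hence, simultaneously for all $t$ and $h$,
\begin{equation}\label{second}
\langle\tilde\nu_t,h\rangle\prec\|(\nabla^2h)^*\|_1 .
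\end{equation}
The difference in (\ref{Qfar}) equals $\iint k^>(x,y)\,d\tilde\nu(x)\,d(\nu+\bar\nu)(y)$. Apply (\ref{second}) in $x$ and (\ref{first}) in $y$, and use (\ref{kernel}).
\end{proof}

The central step of the proof is the following.

\begin{proposition}\label{bootstrap}
Suppose that $\mathrm{H}(\alpha)$ holds for some $\alpha\in[1/2,1]$. Then there is a deterministic number $c$, depending on $f$, $t$ and the initial configuration, such that
\[
\int_0^tQ_s\,ds=c+O_\prec(r^{\alpha'}),\qquad\alpha'=\frac{3+2\alpha}{12-4\alpha}.
\]
\end{proposition}

\begin{proof}
Since $Q_s\prec r$, it suffices to treat $r\ge n^{\eps_0}$ for an arbitrary fixed $\eps_0>0$. Take
\[
R=r^{3/(6-2\alpha)}\in[r^{3/5},r^{3/4}],\qquad M=n^\eps,
\]
with $\eps$ arbitrary but so small that $M^{30}\le R$. Exponents in expressions of the form $M^C$ will not depend on $\eps$.

Call a configuration $(y_j)$ \emph{regular} at time $s$ if $|y_j-\bar x_j(s)|\le M$ and $|y_j-y_k|\ge1/M$ for all $j\ne k$. We use the same term for subsets of the labels. With overwhelming probability, $x(s)$ satisfies these conditions at all times with $M^{1/2}$ in place of $M$.

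\medskip\noindent\emph{Step 1: the deformation.} Write (\ref{micro}) as
\[
dx_i=\Big(b_s(x_i)+\sum_{j\ne i}K^<(x_i-x_j)+w_s(x_i)\Big)ds+\sigma\,dB^i,
\]
where $b=b^0+K^>*\bar\nu$ and $b^0=U-K^<*\rho$ are deterministic. We have $|\nabla b^0|\le C$ and $|\nabla^2b^0|\le C/L$. By (\ref{first}), $K^>*\bar\nu\prec1$ and $\nabla K^>*\bar\nu\prec1/R$.

Define a random vector field $\xi_s$ by
\begin{equation}\label{xi}
(\partial_s+U\cdot\nabla)\xi=w+(\nabla U)\xi-K^<*\dv(\rho\xi),\qquad\xi_0=0 .
\end{equation}
It is adapted, since $w$ is adapted and the coefficients are deterministic.

The operator $K^<*\dv$ is bounded on $L^p$, $1<p<\infty$, uniformly in $R$ and $L$. Indeed, its kernel is a dilate of the fixed Calder\'on--Zygmund distribution $\nabla(\zeta(x)x/4\pi|x|^3)$, plus a function of bounded $L^1$ norm. Gronwall's inequality in the norm $\sum_{k\le2}R^k\|\nabla^k\cdot\|_p$, together with (\ref{wbound}), gives $\sup_s\|\nabla^k\xi_s\|_p\prec L^{3/p}R^{\alpha-2-k}$ for $k\le2$. Take $p$ large and use Sobolev's inequality on unit balls. We obtain
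\begin{equation}\label{xibound}
\sup_s\|\xi_s\|_\infty\prec R^{\alpha-2},\qquad\sup_s\|\nabla\xi_s\|_\infty\prec R^{\alpha-3}.
\end{equation}

Put $\xi_i(s)=\xi_s(\bar x_i(s))$ and $y_i=x_i-\xi_i$. Since $\xi_i$ is differentiable in time,
\begin{equation}\label{yeq}
dy_i=\Big(b_s(y_i)+\sum_{j\ne i}K^<(y_i-y_j)+h_i\Big)ds+\sigma\,dB^i
\end{equation}
for an adapted process $h_i$. We claim that
\begin{equation}\label{residual}
\sup_s\max_i|h_i|\prec R^{\alpha-3}.
\end{equation}
This is smaller by a factor $R$ than the bound on $w$.

By (\ref{xi}) and an integration by parts,
\[
\dot\xi_i=w(\bar x_i)+\nabla b^0(\bar x_i)\xi_i+\int\nabla K^<(\bar x_i-z)\big(\xi_i-\xi(z)\big)\rho(z)\,dz .
\]
The integral converges absolutely because $\xi$ is Lipschitz. Using (\ref{cells}), we get
\[
h_i=\big[w(x_i)-w(\bar x_i)\big]+\big[b(x_i)-b(y_i)-\nabla b^0(\bar x_i)\xi_i\big]+\sum_jh_{ij},
\]
where
\[
h_{ij}=K^<(x_i-x_j)-K^<(y_i-y_j)-\int\nabla K^<(\bar x_i-z)\big(\xi_i-\xi(z)\big)\,dm_j(z).
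\]
The two brackets are $O_\prec(R^{\alpha-3})$ by (\ref{wbound}), (\ref{xibound}) and the bounds on $b$.

With overwhelming probability, every configuration on the segment from $x$ to $y$ is regular. Put $a=|\bar x_i-\bar x_j|$, so that $|\xi_i-\xi_j|\le a\|\nabla\xi\|_\infty$. There are $O(M^3)$ indices $j$ with $a\le10M$, and for these $|h_{ij}|\le CM^4\|\nabla\xi\|_\infty$. If $a>10M$, write the difference of the first two terms of $h_{ij}$ as an average of $\nabla K^<$ applied to $\xi_i-\xi_j$. For $z$ in the support of $m_j$, the argument of $\nabla K^<$ is $\bar x_i-z+O(M)$, and $|\xi_j-\xi(z)|\le M\|\nabla\xi\|_\infty$. Therefore $|h_{ij}|\le CMa^{-3}\|\nabla\xi\|_\infty$. Summation gives $\sum_j|h_{ij}|\le M^C\|\nabla\xi\|_\infty$. As $\eps$ is arbitrary, this proves (\ref{residual}).

Let $\Omega$ be the event that, at all times, $x$ satisfies the regularity conditions with $M^{1/2}$ in place of $M$, and that $|\xi_i|\le M/R$ and $|h_i|\le MR^{\alpha-3}$ for all $i$. This event has overwhelming probability.

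\medskip\noindent\emph{Step 2: the short-range part of $Q$.} By (\ref{Qfar}), the part of $Q_s$ involving $k_s^>$ is deterministic up to $O_\prec(r/R)$. By (\ref{cells}), the remaining part is $\sum_iq_i(s,x(s))$, where for a configuration $z=(z_j)$
\begin{gather*}
q_i(s,z)=\frac1\beta\Delta\varphi_s(z_i)+\frac12\sum_jq_{ij},\\
q_{ij}=\iint k_s^<\,d(\delta_{z_i}-m_i(s))\,d(\delta_{z_j}-m_j(s)).
\end{gather*}

Divide the torus into equal cubes $\Box$ of side comparable to $R$. Let $I_\Box$ be the set of labels with $x_i(0)\in\Box$, and let $I_\Box(a)$ be the set of labels with $x_i(0)$ within distance $a$ of $\Box$. Choose $C_*$ so that $|\bar x_i(s)-\bar x_j(s)|\le2R$ implies $|x_i(0)-x_j(0)|\le C_*R$. On regular configurations, $\sum_{i\in I_\Box}q_i$ involves only labels in $I_\Box(C_*R)$. We regard it as a function of these.

Let $a_\Box(s)$ be the supremum of $|\nabla v_s|+|\nabla^2v_s|$ over the $3R$-neighbourhood of the image of $\Box$ under the flow at time $s$. At the points that enter $q_i$ for $i\in I_\Box$,
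\[
|x-y||k^<|+|x-y|^2|\nabla k^<|+|x-y|^3|\nabla_x\nabla_yk^<|\le Ca_\Box .
\]
Use the mixed derivative when $|\bar x_i-\bar x_j|>10M$. Otherwise use the other two bounds, the separation and $m_j\le\rho$. For regular $z$ this gives
\[
|q_{ij}|+|\nabla_zq_{ij}|\le M^Ca_\Box\,(1+|\bar x_i-\bar x_j|)^{-3}.
\]

For a path $z$ define $Z_\Box(z)=\int_0^t\sum_{i\in I_\Box}q_i(s,z(s))\,ds$, and put $\omega_\Box=M^CR^3\int_0^ta_\Box(s)\,ds$ with $C$ large enough. Then
\begin{equation}\label{Zbound}
|Z_\Box(z)|\le\omega_\Box,\qquad|Z_\Box(z)-Z_\Box(z')|\le\omega_\Box\sup_s\max_{j\in I_\Box(C_*R)}|z_j-z_j'|,
\end{equation}
provided the segment from $z(s)$ to $z'(s)$ is regular on $I_\Box(C_*R)$ for every $s$. By Lemma \ref{dualest} and Minkowski's inequality,
\begin{equation}\label{omega}
\sum_\Box\omega_\Box\le M^Cr,\qquad\Big(\sum_\Box\omega_\Box^2\Big)^{1/2}\le M^CR^{3/2}r^{-1/2}.
\end{equation}

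\medskip\noindent\emph{Step 3: a change of measure.} Put $m=\lfloor R^{3-2\alpha}M^{-26}\rfloor$, and note that $m\ge1$ because $\alpha\le1$. Let $\cG$ be any deterministic collection of at most $m$ cubes. Let $\hat h_i$ equal $h_i$ when $|h_i|\le MR^{\alpha-3}$, and $0$ otherwise. Set
\[
\tilde B_s^i=B_s^i+\sigma^{-1}\int_0^s\hat h_i,\qquad i\in I_\cG:=\bigcup_{\Box\in\cG}I_\Box(M^8R).
\]
We have the deterministic bound
\[
\sum_{i\in I_\cG}\int_0^T|\hat h_i|^2\le Cm(M^8R)^3M^2R^{2\alpha-6}\le C .
\]
By Girsanov's theorem, the $\tilde B^i$, $i\in I_\cG$, are independent Brownian motions under an equivalent measure $\tilde\Pb$, and $\tilde\Ex(d\Pb/d\tilde\Pb)^2\le C$. Thus, for every event $A$,
\begin{equation}\label{contiguity}
\Pb(A)\le C\,\tilde\Pb(A)^{1/2}.
\end{equation}

\medskip\noindent\emph{Step 4: finite speed of propagation.} Lift the paths to $\mathbb{R}^3$. Let $\pi_i^s$ be the nearest-point projection onto the closed ball of radius $M$ about $\bar x_i(s)$. Put $\hat K=(1-\zeta(M\,\cdot))K^<$ and
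\[
\cA_i(s,z)=b_s(z_i)+\sum_{j\ne i}\hat K(\pi_i^sz_i-\pi_j^sz_j).
\]
On $\Omega$, the drift in (\ref{yeq}) equals $\cA_i(s,y)+h_i$. We have $|\cA_i|\le n^{1/2}$. Since $|\nabla\hat K(x)|\le C\min(M^3,|x|^{-3})$, for all $z$ and $z'$
\[
|\cA_i(s,z)-\cA_i(s,z')|\le M^7\max\big\{|z_j-z_j'|:\ |x_j(0)-x_i(0)|\le C_*R\big\}.
\]

For $\Box\in\cG$, let $y^\Box$ be the strong solution of
\[
dy_i^\Box=\cA_i(s,y^\Box)\,ds+\sigma\,d\tilde B^i,\qquad y_i^\Box(0)=x_i(0),\qquad i\in I_\Box(M^8R),
\]
with $y_j^\Box=\bar x_j$ for all other labels. It is a function of the $\tilde B^i$ with $i\in I_\Box(M^8R)$ only.

Put $\delta_k(s)=\max\{|y_i-y_i^\Box|:i\in I_\Box(kC_*R)\}$. On $\Omega$, the noise terms cancel for the labels in $I_\Box(M^8R)$. So $\delta_k\le n$ for all $k$, and
\[
\delta_k(s)\le M^7\int_0^s\delta_{k+1},\qquad k\le k_*:=\lfloor M^8/C_*\rfloor .
\]
Iteration gives $\delta_1\le n(M^7T)^{k_*}/k_*!\le1/n$. Hence $|x_i-y_i^\Box|\le2M/R$ on $\Omega$, for all $i\in I_\Box(C_*R)$.

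Let $\hat Z_\Box=Z_\Box(y^\Box)$ if $y^\Box$ is regular on $I_\Box(C_*R)$ at all times, and let $\hat Z_\Box=0$ otherwise. By (\ref{Zbound}), $|\hat Z_\Box|\le\omega_\Box$ always, and
\begin{equation}\label{replace}
|Z_\Box(x)-\hat Z_\Box|\le2M\omega_\Box/R\quad\text{on }\Omega .
\end{equation}

The collection $\cG$ splits into $O(M^{24})$ classes, within each of which the sets $I_\Box(M^8R)$ are disjoint. Within a class, the $\hat Z_\Box$ are independent under $\tilde\Pb$. By Hoeffding's inequality and (\ref{contiguity}),
\begin{equation}\label{hoeffding}
\Big|\sum_{\Box\in\cG}\big(\hat Z_\Box-\tilde\Ex\hat Z_\Box\big)\Big|\le M^{25}\Big(\sum_{\Box\in\cG}\omega_\Box^2\Big)^{1/2}
\end{equation}
with overwhelming $\Pb$-probability, uniformly in $\cG$.

\medskip\noindent\emph{Step 5: summation.} We use a sorting device familiar from compressed sensing \cite{CRT}. Order the cubes by decreasing $\omega_\Box$, and cut the list into consecutive groups $\cG_1,\cG_2,\ldots$ of $m$ cubes, the last possibly smaller. Each weight in $\cG_{l+1}$ is at most the average weight in $\cG_l$. Therefore
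\[
\sum_l\Big(\sum_{\Box\in\cG_l}\omega_\Box^2\Big)^{1/2}\le\Big(\sum_\Box\omega_\Box^2\Big)^{1/2}+m^{-1/2}\sum_\Box\omega_\Box .
\]
Apply Steps 3 and 4 to each group, with its own measure $\tilde\Pb$, and take a union bound under $\Pb$. The numbers $\tilde\Ex\hat Z_\Box$ are deterministic. By (\ref{Qfar}), (\ref{omega}), (\ref{replace}) and (\ref{hoeffding}), there is a deterministic $c$ such that, with overwhelming probability,
\[
\Big|\int_0^tQ_s\,ds-c\Big|\le M^C\Big(R^{3/2}r^{-1/2}+R^{\alpha-3/2}r+\frac rR\Big).
\]
By the choice of $R$, the first two terms in the bracket both equal $r^{\alpha'}$. The third is no larger than the second, since $\alpha\ge1/2$.
\end{proof}

To finish the proof of Theorem \ref{main}, apply Proposition \ref{bootstrap} three times. By (\ref{centre}) and the bound $\Gamma_t^n(f)\prec r^{1/2}$, the statement $\mathrm{H}(\alpha)$ implies $\mathrm{H}(\max(\alpha',1/2))$.
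\begin{itemize}
\item We know $\mathrm{H}(1)$, and $\alpha=1$ gives $\alpha'=5/8$. Hence $\mathrm{H}(5/8)$ holds.
\item The value $\alpha=5/8$ gives $\alpha'=17/38<1/2$. Hence $\mathrm{H}(1/2)$ holds.
\item The value $\alpha=1/2$ gives $\alpha'=2/5$. By (\ref{centre}), this is (\ref{approx}).
\end{itemize}
Formula (\ref{cov}) and the bound on its main term were proved in Lemmas \ref{decomposition} and \ref{dualest}. \qed

\section{Proof of Proposition \ref{gibbsadm}}\label{secgibbs}

We bound the electric potential by removing or inserting one particle. For related estimates, obtained by moving particles, see \cite{CH,Th}.

In microscopic coordinates the Gibbs weight is $\exp\{-\beta\sum_{i<j}G(x_i-x_j)\}$. For $k$ particles on the same torus, let $\mathcal{Z}_k$ be its integral against normalized Lebesgue measure, and let $\Ex_k$ be the corresponding expectation. Put $\psi(x)=\sum_jG(x-x_j)$ and $\psi_i=\sum_{j\ne i}G(x_i-x_j)$. By translation invariance, for every $x$,
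\[
\Ex_ke^{-\beta\psi(x)}=\frac{\mathcal{Z}_{k+1}}{\mathcal{Z}_k}=\frac{1}{\Ex_{k+1}e^{\beta\psi_1}} .
\]
Since $\Ex_k\psi(x)=0$, Jensen's inequality with $k=n-1$ gives $\Ex_ne^{\beta\psi_i}\le1$.

The kernel $G*\eta*\eta$ is bounded and positive definite, and $G_0\ge0$. So (\ref{split}) gives the classical stability bound $\sum_i\psi_i\ge-Cn$ for $n+1$ particles (compare \cite{LN}). By symmetry $\Ex_{n+1}\psi_1\ge-C$. Jensen's inequality with $k=n$ then gives $\Ex_ne^{-\beta\psi(x)}\le C$. By convexity, the same bound holds for $\Psi=\eta*\eta*\psi$.

Let $M=(\log n)^2$. The function $\Psi$ is $Cn$-Lipschitz. By Markov's inequality and a union bound, with overwhelming probability
\[
\max_i\psi_i\le M,\qquad\min\Psi\ge-M .
\]
By (\ref{split}),
\[
\psi_i=\Psi(x_i)+\sum_{j\ne i}G_0(x_i-x_j)+O(1).
\]
It follows that $\Psi(x_i)\le CM$ and $\sum_{j\ne i}G_0(x_i-x_j)\le CM$. So the particles are $c/M$-separated, and each unit ball contains $O(M)$ of them.

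Consequently $\Delta\Psi=1-\sum_j\eta*\eta(\cdot-x_j)$ is $O(M)$. At a maximum of $\Psi$ the Laplacian is nonpositive, so there is a particle within distance $1$. Harnack's inequality for the Poisson equation, applied to $\Psi+M\ge0$, now gives $\|\Psi\|_\infty\le CM$.

Let $\Psi_M$ be the mollification of $\Psi$ on scale $M$. Then $|\nabla\Psi_M|\le C$ and $|\Delta\Psi_M|\le C/M\le1/2$. The density $1-\Delta\Psi_M$ is obtained by smearing each particle over a distance $O(M)$. The densities $1-s\Delta\Psi_M$, $0\le s\le1$, solve the continuity equation with the bounded velocity $\nabla\Psi_M/(1-s\Delta\Psi_M)$. Hence the particles can be coupled to Lebesgue measure with displacements $O(M)$. Since $CM\le(\log n)^3$ for large $n$, the configuration is admissible. \qed

\begin{thebibliography}{99}

\bibitem{AS} S. Armstrong, S. Serfaty, Local laws and rigidity for Coulomb gases at any temperature, Annals of Probability 49 (2021) 46--121

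\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem, Advances in Theoretical and Mathematical Physics 23 (2019) 841--1002

\bibitem{Be} M. Bender, Global fluctuations in general $\beta$ Dyson's Brownian motion, Stochastic Processes and their Applications 118 (2008) 1022--1042

\bibitem{BLL} A. Bertozzi, T. Laurent, F. L\'eger, Aggregation and spreading via the Newtonian potential: the dynamics of patch solutions, Mathematical Models and Methods in Applied Sciences 22 (2012) 1140005

\bibitem{BCF} F. Bolley, D. Chafa\"i, J. Fontbona, Dynamics of a planar Coulomb gas, Annals of Applied Probability 28 (2018) 3152--3183

\bibitem{CRT} E. Cand\`es, J. Romberg, T. Tao, Stable signal recovery from incomplete and inaccurate measurements, Communications on Pure and Applied Mathematics 59 (2006) 1207--1223

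\bibitem{CH} A. Cohen, F. Hern\'andez, A simple bound on fluctuations in the 3D Coulomb gas, preprint (2025)

\bibitem{CF} R. Coifman, C. Fefferman, Weighted norm inequalities for maximal functions and singular integrals, Studia Mathematica 51 (1974) 241--250

\bibitem{DGR} M. Delgadino, R. Gvalani, M. Rosenzweig, Sharp mean-field estimates for diffusive log/Riesz gases in the Hilbert--Schmidt regime, arXiv:2609.02743 (2026)

\bibitem{Du} M. Duerinckx, Mean-field limits for some Riesz interaction gradient flows, SIAM Journal on Mathematical Analysis 48 (2016) 2269--2300

\bibitem{Fr} J. Fritz, Gradient dynamics of infinite point systems, Annals of Probability 15 (1987) 478--514

\bibitem{HL} J. Huang, B. Landon, Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials, Probability Theory and Related Fields 175 (2019) 209--253

\bibitem{Is} S. Israelsson, Asymptotic fluctuations of a particle system with singular interaction, Stochastic Processes and their Applications 93 (2001) 25--56

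\bibitem{Jo} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, Duke Mathematical Journal 91 (1998) 151--204

\bibitem{La} R. Lang, Unendlich-dimensionale Wienerprozesse mit Wechselwirkung I, Zeitschrift f\"ur Wahrscheinlichkeitstheorie und verwandte Gebiete 38 (1977) 55--72

\bibitem{LS} T. Lebl\'e, S. Serfaty, Fluctuations of two dimensional Coulomb gases, Geometric and Functional Analysis 28 (2018) 443--508

\bibitem{Se1} S. Serfaty, Mean field limit for Coulomb-type flows (appendix with M. Duerinckx), Duke Mathematical Journal 169 (2020) 2887--2935

\bibitem{Se2} S. Serfaty, Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature, Annales de l'Institut Henri Poincar\'e, Probabilit\'es et Statistiques 59 (2023) 1074--1142

\bibitem{Sp} H. Spohn, Dyson's model of interacting Brownian motions at arbitrary coupling strength, Markov Processes and Related Fields 4 (1998) 649--661

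\bibitem{Th} E. Thoma, Overcrowding and separation estimates for the Coulomb gas, Communications on Pure and Applied Mathematics 77 (2024)

\bibitem{Un} J. Unterberger, Global fluctuations for 1D log-gas dynamics, Stochastic Processes and their Applications 128 (2018) 4104--4153

\bibitem{WZZ} Z. Wang, X. Zhao, R. Zhu, Gaussian fluctuations for interacting particle systems with singular kernels, Archive for Rational Mechanics and Analysis 247 (2023), article 101

\end{thebibliography}
\end{document}
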